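\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Superscars and quantum limits]{Superscars and quantum limits\\ on translation surfaces}
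\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on almost every translation surface, every cylinder of closed geodesics carries the superscars predicted by Bogomolny and Schmit. For each transverse index $n$ and a density-one set of longitudinal indices $m$, two Laplace eigenfunctions lie within $m^{-1/4+\eps}$ of the span of the Dirichlet modes of the cylinder. It follows that eigenfunctions localize in momentum along any prescribed line, which was known only for quasimodes. The same holds for almost every affine image of the regular octagon.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about eigenfunctions that live on one family of closed geodesics. A translation surface $X$ is a closed connected Riemann surface, here of genus at least two, with a nonzero holomorphic one-form $dx+i\,dy$. The metric $dx^2+dy^2$ is flat outside the finite set $\Sigma$ of zeros of the form, and each zero is the tip of a flat cone of angle at least $4\pi$. Let $\Delta_X$ be the Friedrichs extension of $-\pa_x^2-\pa_y^2$.

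A \emph{cylinder} is a maximal open subset $C$ of $X\setminus\Sigma$ isometric to $(\R/L\Z)\times(0,w)$. Rotate $X$ so that $C$ is horizontal, and for integers $m,n\geq1$ put
\begin{equation}\label{def:scar}
u^\pm_{m,n}=\sqrt{\tfrac{2}{Lw}}\;e^{\pm2\pi imx/L}\sin\frac{\pi ny}{w}\;\mathbf 1_C,
\qquad E_{m,n}=\Big(\frac{2\pi m}{L}\Big)^2+\Big(\frac{\pi n}{w}\Big)^2 .
\end{equation}
Let $\cS_{m,n}\subset L^2(X)$ be the plane spanned by $u^\pm_{m,n}$. Its elements are called superscars. They solve $\Delta_Xu=E_{m,n}u$ except on $\pa C$, where they vanish although the surface has no wall there. Bogomolny and Schmit \cite{BS} argued that repeated grazing diffraction by the cone points on $\pa C$ acts like a Dirichlet wall. They predicted that a superscar is spread over an energy range of width
\begin{equation}\label{width}
\Gamma\sim n^2m^{-1/2},
\end{equation}
which for fixed $n$ is much less than the mean level spacing. They worked with rational polygons, which unfold to translation surfaces. For surfaces we formulate their prediction as follows.

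\begin{conjecture}[Superscar conjecture]\label{conj}
For every cylinder and every $n$, there are normalized eigenfunctions $\phi_m$ of $\Delta_X$ with $\dist(\phi_m,\cS_{m,n})\to0$ along a sequence $m\to\infty$.
\end{conjecture}

Superscars have been observed numerically and in microwave cavities \cite{BS,Bog,Exp}; for a sceptical view see \cite{Gi}. On the rigorous side, a smooth cutoff in $y$ gives quasimodes of width $O(1)$ in $C$, see Hillairet \cite{Hi}. Such a quasimode may be shared among many eigenfunctions, as discussed by Zelditch \cite{Ze}. Hassell, Hillairet and Marzuola \cite{HHM} showed that eigenfunctions keep a definite mass in any neighbourhood of $\Sigma$. Marklof and Rudnick \cite{MR} showed that a density-one sequence of eigenfunctions equidistributes in position. The work closest to ours is that of Friedland and Uebersch\"ar \cite{FU1,FU2}, who studied the conjecture as a statement about localization in momentum. For any prescribed direction they constructed localized quasimodes of energy $E$ and width $O(E^{3/8+\eps})$. For true eigenfunctions, such localization is known in the different model of a point scatterer on a torus \cite{KU,KR}.

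We call a pair $(m,n)$ \emph{$\eps$-realized} if $\Delta_X$ has two real orthonormal eigenfunctions $\phi_1,\phi_2$, with eigenvalues $E_1,E_2$, such that
\begin{equation}\label{realized}
\dist(\phi_i,\cS_{m,n})+|E_i-E_{m,n}|\leq n^2m^{-\frac14+\eps},\qquad i=1,2 .
\end{equation}
We call the cylinder $C$ \emph{scarred} if for every $\eps>0$:
\begin{enumerate}
\item[(a)] for each fixed $n$, the pair $(m,n)$ is $\eps$-realized for a set of $m$ of density one;
\item[(b)] all but $o(M^{10/9})$ of the pairs with $m\leq M$ and $n\leq m^{1/9}$ are $\eps$-realized.
\end{enumerate}
A stratum is the space of all translation surfaces with given cone angles. It carries the Masur--Veech measure class, which is that of Lebesgue measure in period coordinates \cite{Zo}. Our main result is the following.

\begin{theorem}\label{thm:main}
On almost every translation surface in any stratum, every cylinder is scarred. In particular Conjecture \ref{conj} holds for almost every translation surface.
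\end{theorem}

The proof also applies to some families of measure zero.

\begin{theorem}\label{thm:per}
Suppose that $X$ is the closure of a union of at least two parallel cylinders. Let $C$ be one of them, with circumference incommensurable with that of each of the others. Then $gC$ is scarred in $gX$ for almost every $g\in GL_2^+(\R)$.
\end{theorem}

\begin{remark}
The regular octagon with opposite sides identified is the unfolding of the $\pi/8$ right triangle studied in \cite{BS}. An affine automorphism takes the direction of any of its cylinders to that of a side or of a long diagonal \cite{Ve,SU}. Each of these two directions has two cylinders, with circumferences in the ratio $\sqrt2$ and $1+\sqrt2$ respectively. So all cylinders are scarred on almost every affine image of the octagon.
\end{remark}

A \emph{quantum limit} is a limit, as a measure on $(X\setminus\Sigma)\times\mathbb S^1$, of the microlocal lifts of normalized eigenfunctions with eigenvalues tending to infinity. For a unit vector $\theta$ let $\nu_\theta=\frac12(\delta_\theta+\delta_{-\theta})$.

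\begin{corollary}\label{cor}
Suppose that all cylinders of $X$ are scarred.
\begin{enumerate}
\item[(i)] For every cylinder $C$, with direction $\theta$, and every $n\geq1$, the measure $\frac2{Lw}\sin^2(\pi ny/w)\mathbf 1_C\,dx\,dy\otimes\nu_\theta$ is a quantum limit.
\item[(ii)] For every $\theta\in\mathbb S^1$ there is a probability measure $\mu$ such that $\mu\otimes\nu_\theta$ is a quantum limit. For almost every $\theta$ one can take $\mu$ to be normalized area.
\end{enumerate}
\end{corollary}

Our argument has a parallel in the treatment of diffraction by Jia, Zhang and Zheng \cite{JZZ}, which builds on \cite{CT,BFM}. To bound Bochner--Riesz means on a flat cone, they split the kernel into a geometric wave, cut off sharply at the shadow boundary, and a diffracted wave. At frequency $k$ the singular part of the latter sits in a transition zone of width $k^{-1/2}$, and the gain comes from the narrowness of that zone. Eigenfunctions can be described in a similar way. The superscar is the geometric wave, $\pa C$ is its shadow boundary, and we control the rest through averages over transition zones.

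An eigenfunction is diffracted infinitely often, so we cannot use the explicit kernel of one cone. Instead we stretch the surface and average over the stretching parameter. Varying a parameter to control spectral clusters is Hassell's idea \cite{Ha}, and eigenvalue branches under stretching were studied by Hillairet and Judge \cite{HJ}. Lemmas \ref{lem:av} and \ref{lem:count} are versions of spectral averaging and of the Wegner estimate for random operators \cite{We,CH}. We add three comments on related problems.

\begin{itemize}
\item For fixed $n$, the error in \eqref{realized} is $\Gamma^{1/2}m^{\eps}$, with $\Gamma$ as in \eqref{width}. By (b), at least $cE^{5/9}$ orthonormal eigenfunctions with eigenvalue below $E$ concentrate on each scarred cylinder. This bounds from below the exceptional set in the theorem of \cite{MR}. We do not expect the exponent $1/9$ to be optimal.

\item For bouncing-ball modes in billiards see \cite{Ha,LL,LZ}. In a stadium, a wave that leaves the rectangle is deflected by the wall. On a translation surface it keeps its direction and returns to $\pa C$ again and again. We show that it interferes destructively with itself along a loop, and that the loop can be chosen at only a logarithmic cost (Lemma \ref{lem:loop}).

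\item Unfoldings of rational polygons form a null set, and our theorems say nothing about an individual polygon. We also do not address the further suggestion in \cite{BS} that superscars account for a positive proportion of the spectrum.
\end{itemize}

Section \ref{sec:av} sets up the averaging and the estimates in the transition zone. Section \ref{sec:main} derives the results above from a non-resonance statement, Proposition \ref{prop:NR}, which is proved in Section \ref{sec:NR}. Appendix \ref{sec:app} contains two geometric lemmas.

\section{Spectral averaging and the transition zone}\label{sec:av}

Throughout, $\|\cdot\|$ is the $L^2$ norm and $k\geq2$.

\subsection{Spectral averaging}
For $s\in[1,2]$ let $X_s$ be the image of $X$ under $(x,y)\mapsto(x,s^{-1/2}y)$. Then $\Delta_{X_s}$ is unitarily equivalent to
\[
H_s=-\pa_x^2-s\pa_y^2\quad\text{on }L^2(X),
\]
with form domain $H^1(X)$. This is a holomorphic family of type (B) with compact resolvent. By \cite[Chapter VII, \S\S3--4]{Ka}, there is an orthonormal basis of eigenfunctions $\phi_j(s)$, with eigenvalues $E_j(s)$, all analytic in $s$. Put
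\[
\langle\phi,\psi\rangle_*=\langle\phi,\psi\rangle+\langle\pa_y\phi,\pa_y\psi\rangle .
\]

\begin{lemma}\label{lem:av}
Let $\Lambda$ be a linear functional on $H^1(X)$ with $|\Lambda\phi|\leq B\|\phi\|_*$. Then for every interval $I$,
\[
\int_1^2\sum_j\mathbf 1_I(E_j(s)+s)\,|\Lambda\phi_j(s)|^2\,ds\leq B^2|I| .
\]
\end{lemma}

\begin{proof}
Differentiating $\langle H_s\phi_j,\phi_l\rangle=E_j\delta_{jl}$ gives
\begin{equation}\label{HF}
\langle\pa_y\phi_j(s),\pa_y\phi_l(s)\rangle=E_j'(s)\delta_{jl}\quad\text{whenever }E_j(s)=E_l(s).
\end{equation}
So $\lambda_j(s)=E_j(s)+s$ has derivative $\|\phi_j(s)\|_*^2\geq1$. Fix $\lambda$. For each $j$ such that $\lambda_j(s_j)=\lambda$ for some $s_j\in[1,2]$, put $\psi_j=\phi_j(s_j)$. Then
\[
\langle\pa_x\psi_j,\pa_xf\rangle+s_j\langle\psi_j,f\rangle_*=\lambda\langle\psi_j,f\rangle,\qquad f\in H^1(X).
\]
Hence $\langle\psi_j,\psi_l\rangle_*=0$ if $s_j\neq s_l$. By \eqref{HF}, this also holds if $s_j=s_l$ and $j\neq l$. Bessel's inequality gives $\sum_j|\Lambda\psi_j|^2/\|\psi_j\|_*^2\leq B^2$. Integrate over $\lambda\in I$, and substitute $\lambda=\lambda_j(s)$ in the $j$-th term.
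\end{proof}

We measure functionals at frequency $k$ by the seminorm
\begin{equation}\label{def:norm}
[\Lambda]_k=\sup_{1\leq A\leq\sqrt k}\Big(\frac1A\int_1^2\sum_{|E_j(s)-k^2|\leq A}|\Lambda\phi_j(s)|^2\,ds\Big)^{1/2}.
\end{equation}
By Lemma \ref{lem:av},
\begin{equation}\label{star}
|\Lambda\phi|\leq B\|\phi\|_*\ \text{ for all }\phi\quad\Longrightarrow\quad[\Lambda]_k\leq\sqrt3\,B .
\end{equation}

\subsection{Amplitudes in the transition zone}
A \emph{box} is a product $I\times J$ embedded in $X\setminus\Sigma$ by the coordinates $(x,y)$. Here $J$ is an open interval, and $I$ is an open interval or a circle $\R/L\Z$ with $kL\in2\pi\Z$. For $G\in C_c^\infty(I\times J)$, $\kappa\in C_c^\infty(I)$ and $y\in\overline J$, define
\[
\Lambda_G\phi=\iint G\,e^{-ikx}\phi\,dx\,dy,\qquad
\ell_{\kappa,y}\phi=\int\kappa(x)e^{-ikx}\phi(x,y)\,dx .
\]

\begin{lemma}\label{lem:box}
With absolute constants,
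\begin{gather}
[\Lambda_{\pa_yG}]_k\lesssim\|G\|,\qquad
[\Lambda_{\pa_xG}]_k\lesssim k^{-1}\|\pa_yG\|+k^{-1}\|\pa_x^2G\|+k^{-1/2}\|G\|,\label{div}\\
[\ell_{\kappa,y}-\ell_{\kappa,y'}]_k\lesssim|y-y'|^{1/2}\|\kappa\|.\label{holder}
\end{gather}
With constants depending only on upper and lower bounds for $|I|$ and $|J|$,
\begin{equation}\label{line}
[\ell_{\kappa,y}]_k\lesssim\|\kappa\|,\qquad\text{and}\qquad
[\ell_{\kappa,y}]_k\lesssim k^{-1/4}\|\kappa\|_{C^1}\quad\text{if }\int\kappa=0 .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{div} follows from \eqref{star} after an integration by parts. If $H_s\phi=E\phi$, testing the equation against $Ge^{-ikx}$ gives
\[
2ik\,\Lambda_{\pa_xG}\phi=s\Lambda_{\pa_y^2G}\phi+\Lambda_{\pa_x^2G}\phi+(E-k^2)\Lambda_G\phi .
\]
In \eqref{def:norm} we have $s\leq2$ and $|E-k^2|\leq\sqrt k$, so the second bound follows from the first and \eqref{star}. The bound \eqref{holder} and the first bound in \eqref{line} follow from \eqref{star} and the fundamental theorem of calculus in $y$.

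If $\int\kappa=0$, write $\kappa=K'$ with $K\in C_c^\infty(I)$. Choose a bump function $b\in C_c^\infty(J)$ of integral one and width about $k^{-1/2}$, supported within $O(k^{-1/2})$ of $y$. Let $G=K\otimes b$. By \eqref{holder}, $[\ell_{\kappa,y}-\Lambda_{\pa_xG}]_k\lesssim k^{-1/4}\|\kappa\|$. Since $\|b\|\lesssim k^{1/4}$ and $\|b'\|\lesssim k^{3/4}$, \eqref{div} gives $[\Lambda_{\pa_xG}]_k\lesssim k^{-1/4}\|\kappa\|_{C^1}$.
\end{proof}

A transition zone has length one and width $k^{-1/2}$. It therefore has unit size in the flat metric
\[
g_k=dx^2+k\,dy^2 .
\]
Let $r_k(z)$ be the radius of the largest open Euclidean $g_k$-disc centred at $z$ that is embedded in $X\setminus\Sigma$. This function is $1$-Lipschitz for $g_k$. Moreover $r_1\leq r_k$, and $r_k\lesssim k^{1/4}$ by comparing areas. For a path $\beta$ in $X\setminus\Sigma$, let $|\beta|_k$ be the integral of $1/r_k$ with respect to $g_k$-arclength.

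Fix $h\in C_c^\infty(-1,1)$ with $\int h=1$, and put $h_r=r^{-1}h(\cdot/r)$. In coordinates centred at $z$, and for $0<r\leq r_k(z)/10$, define the \emph{amplitudes}
\[
a_{z,r}\phi=\iint h_r(x)\,k^{1/2}h_r(k^{1/2}y)\,e^{-ikx}\phi\,dx\,dy,\qquad a_z=a_{z,\,r_1(z)/10}.
\]
Suppose $r_1(z)\geq c$. The functional $a_z$ is an average of functionals $\ell_{h_r,y}$ with $|y|\lesssim k^{-1/2}$. So for $\kappa$ supported in $|x|\leq r_1(z)/10$, Lemma \ref{lem:box} gives
\begin{equation}\label{amp}
[a_z]_k\lesssim1,\qquad
\Big[\ell_{\kappa,0}-\Big(\int\kappa\Big)a_z\Big]_k\lesssim k^{-1/4}\|\kappa\|_{C^1}.
\end{equation}
The constants depend only on $c$ and the area of $X$. The next lemma shows that, up to a small error, amplitudes are transported like the plane wave $e^{ikx}$.

\begin{lemma}\label{lem:transport}
Let $\beta$ be a path from $z$ to $z'$. Assume $r_1(z),r_1(z')\geq c$, and $r_k\geq c$ on $\beta$. Then
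\[
\big[a_{z'}-e^{ik\int_\beta dx}a_z\big]_k\lesssim k^{-1/4}\big(\log k+|\beta|_k\big),
\]
with a constant depending only on $c$ and an upper bound for the area of $X$.
\end{lemma}

\begin{proof}
Put $Y=k^{1/2}y$. Let $F(x,Y)$ be smooth and supported in an embedded square $|x|,|Y|\leq R$ with $R\gtrsim c$. Assume $\iint F=0$ and $|\pa^\alpha F|\lesssim R^{-2-|\alpha|}$ for $|\alpha|\leq2$. We claim that
\begin{equation}\label{step}
[\Lambda_{k^{1/2}F}]_k\lesssim k^{-1/4}.
\end{equation}
Let $F_0(Y)=\int F(x,Y)\,dx$ and
\[
F_1=\int_{-\infty}^x\big(F(t,Y)-h_R(t)F_0(Y)\big)\,dt,\qquad F_2=h_R(x)\int_{-\infty}^YF_0 .
\]
These are supported in the square, satisfy $|\pa^\alpha F_i|\lesssim R^{-1-|\alpha|}$, and give $k^{1/2}F=\pa_xG+\pa_yF_2$ with $G=k^{1/2}F_1$. In $L^2(dx\,dy)$,
\[
\|F_2\|\lesssim k^{-1/4},\quad\|G\|\lesssim k^{1/4},\quad\|\pa_yG\|\lesssim k^{3/4}R^{-1},\quad\|\pa_x^2G\|\lesssim k^{1/4}R^{-2}.
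\]
So \eqref{step} follows from \eqref{div}.

The difference $a_{p,r}-a_{p,r'}$ has the form in \eqref{step} when $c\lesssim r/2\leq r'\leq r$. In $O(\log k)$ such steps we pass from $a_z$ to $a_{z,r_k(z)/10}$, and likewise at $z'$. Next let $\beta'$ be an arc of $\beta$ from $p$ to $p'$, of $g_k$-length at most $r_k(p)/10$. In coordinates centred at $p$,
\[
e^{-ik\int_{\beta'}dx}\,a_{p',\,r_k(p')/10}-a_{p,\,r_k(p)/10}
\]
also has the form in \eqref{step}, with $R=r_k(p)/4$. Finally, $\beta$ is a concatenation of $O(1+|\beta|_k)$ such arcs.
\end{proof}

\subsection{Reduction to one parameter}\label{sec:red}
The period coordinates of $X$ are the classes $\bx=[dx]$ and $\by=[dy]$ in $H^1(X,\Sigma;\R)$. Triangulate $X$ by saddle connections, that is, by segments joining cone points. A nearby surface is obtained by changing the side vectors of the triangles, and it is identified with $X$ by a map that is affine on each triangle. Under these identifications the quadratic forms and the planes $\cS_{m,n}$ vary continuously. Hence being $\eps$-realized is a closed condition, and all sets and functions of the parameters used below are Borel.

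Cylinders persist under small changes of the periods. Let $\cV$ be the space of pairs $(X,C)$, with $X$ in a given stratum and $C$ a horizontal cylinder. It is covered by countably many charts, each an open subset of a hyperplane $\{\by(\gamma)=0\}$, where $\gamma$ is the core curve of $C$. We use Lebesgue measure in these charts. Call $(X,C)\in\cV$ \emph{good} if $C$ is scarred in $X_s$ for almost every $s\in[1,2]$.

\begin{lemma}\label{lem:red}
If almost every pair in $\cV$ is good, then Theorem \ref{thm:main} holds. If every pair in $\cV$ satisfying the hypothesis of Theorem \ref{thm:per} is good, then that theorem holds.
\end{lemma}

\begin{proof}
In the first case, Fubini's theorem gives an $s$ such that $C$ is scarred in $X_s$ for almost every $(X,C)$. The map $X\mapsto X_s$ is a bijection of $\cV$ that is linear in charts, so $C$ is scarred for almost every pair in $\cV$. Being scarred is invariant under rotations. So the pairs $(X,C)$ with $C$ in any direction and not scarred form a null set. Its projection to the stratum is a countable union of null sets.

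The hypothesis of Theorem \ref{thm:per} is invariant under $GL_2^+(\R)$. Take $C$ horizontal, and write $g$ as a rotation times $\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$ with $a,d>0$. Stretching replaces $d$ by $s^{-1/2}d$. So for all $a,b$ the conclusion holds for almost every $d$, and Fubini's theorem applies again.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:per}}\label{sec:main}

Let $C_1=C,C_2,\dots,C_p$ be horizontal cylinders, all of circumference $L$, with widths $w_1=w,w_2,\dots,w_p$. Put
\[
\cC=C_1\cup\dots\cup C_p,\qquad K_c=\{z\in X\setminus(\Sigma\cup\cC):r_1(z)\geq c\}.
\]
Let $Z\subset X\setminus\Sigma$ be a finite set containing a point on the top and a point on the bottom of each $C_i$. We call $(X,C)$ \emph{non-resonant} if $\cC$ and $Z$ can be chosen with the following two properties. First, $w_i/w\notin\Q$ for $i\geq2$. Second, for all $c,\eps>0$, the bounds
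\begin{equation}\label{NR}
\max_{z\in Z}\,[a_z]_k\leq k^{-\frac14+\eps},\qquad\int_{K_c}[a_z]_k^2\,dz\leq k^{-\frac14+\eps},\qquad k=\frac{2\pi m}L,
\end{equation}
hold for a set of $m$ of density one. Here $dz$ is area. By Lemma \ref{lem:red}, both theorems follow from the next two propositions.

\begin{proposition}\label{prop:NR}
Almost every pair in $\cV$ is non-resonant. So is every pair in $\cV$ that satisfies the hypothesis of Theorem \ref{thm:per}.
\end{proposition}

\begin{proposition}\label{prop:good}
Every non-resonant pair is good.
\end{proposition}

In this section we prove Proposition \ref{prop:good}. Fix $0<\eps<1/200$. Constants may depend on $X$ and $\eps$, but not on $m,n,s$. Let $m$ be large and satisfy \eqref{NR}, where $c=c(X)$ is chosen in the proof of Lemma \ref{lem:obs}. Let $n\leq m^{1/9}$ and $\eta=\pi n/w$, and assume that
\begin{equation}\label{sin}
|\sin\eta w_i|\geq k^{-\eps},\qquad 2\leq i\leq p .
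\end{equation}
On $X_s$ the superscar has energy $E=E(s)=k^2+s\eta^2$. Put
\[
\delta=k^{-2\eps},\qquad W(s)=\operatorname{span}\{\phi_j(s):|E_j(s)-E(s)|\leq\delta\},
\]
and let $\Pi$ be the orthogonal projection onto $\cS_{m,n}$. Both $W(s)$ and $\cS_{m,n}$ are invariant under complex conjugation. For a nonnegative Hermitian form $Q$ write
\[
\Av Q=\int_1^2\Tr\big(Q|_{W(s)}\big)\,ds .
\]
Taking $A=2\eta^2+1$ in \eqref{def:norm}, we get for every functional $\Lambda$
\begin{equation}\label{Av}
\Av|\Lambda|^2\lesssim n^2[\Lambda]_k^2 .
\end{equation}

In the coordinates of $C_i$, consider the Fourier coefficient
\[
v_i(y)=\frac1L\int_0^Le^{-ikx}\phi(x,y)\,dx,\qquad0\leq y\leq w_i,
\]
which we also regard as a functional of $\phi$. Let $z=(x_0,y_0)$ be a point of the closed cylinder with $r_1(z)\gtrsim1$. Apply \eqref{line} on $C_i$ to $\kappa=h_r(\cdot-x_0)-1/L$, where $r=r_1(z)/10$. With \eqref{amp} this gives
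\begin{equation}\label{av}
[a_z-e^{ikx_0}v_i(y_0)]_k\lesssim k^{-1/4}.
\end{equation}
Taking $z\in Z$ and using \eqref{NR}, we obtain
\begin{equation}\label{wall}
[v_i(0)]_k+[v_i(w_i)]_k\lesssim k^{-\frac14+\eps}.
\end{equation}
This is the Dirichlet wall of Bogomolny and Schmit, in an averaged sense.

\subsection{The diffracted part}

\begin{lemma}\label{lem:diff}
For $u=u^\pm_{m,n}$,
\[
\int_1^2\Big(\dist(u,W(s))^2+\sum_{\phi_j\in W(s)}|E_j-E|^2|\langle\phi_j,u\rangle|^2\Big)ds\lesssim n^4k^{-\frac12+6\eps}.
\]
\end{lemma}

\begin{proof}
By conjugation we may take $u=u^+_{m,n}$. For $\phi=\phi_j(s)$ we have $-s(v_1''+\eta^2v_1)=(E_j-E)v_1$. Multiplying by $\sin\eta y$ and integrating by parts gives
\[
|E_j-E|\,|\langle\phi_j,u\rangle|\lesssim n\big(|v_1(0)|+|v_1(w)|\big).
\]
By \eqref{wall}, and \eqref{def:norm} with $A=B+2\eta^2+1$,
\[
\int_1^2\sum_{|E_j-E|\leq B}|E_j-E|^2|\langle\phi_j,u\rangle|^2\,ds\lesssim n^2(B+n^2)k^{-\frac12+2\eps},\qquad 0<B\leq\tfrac12\sqrt k .
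\]
The case $B=\delta$ bounds the second term in the lemma. Dividing by $B^2$ and summing over dyadic $B$, we get
\[
\int_1^2\sum_{\delta<|E_j-E|\leq\sqrt k/2}|\langle\phi_j,u\rangle|^2\,ds\lesssim\delta^{-2}n^4k^{-\frac12+2\eps}.
\]
For the remaining $j$, let $\tilde u$ be $u$ times a smooth cutoff in $y$ that vanishes within $\rho$ of $\pa C$ and equals one beyond $2\rho$. Then $\|u-\tilde u\|^2\lesssim n^2\rho^3$ and $\|(H_s-E)\tilde u\|^2\lesssim n^2\rho^{-1}$. With $\rho=k^{-1/4}$,
\[
\sum_{|E_j-E|>\sqrt k/2}|\langle\phi_j,u\rangle|^2\lesssim n^2\rho^3+n^2(k\rho)^{-1}\lesssim n^2k^{-3/4}.\qedhere
\]
\end{proof}

\subsection{The number of eigenvalues in the window}
It remains to show that $W(s)$ usually contains nothing but the superscars.

\begin{lemma}\label{lem:obs}
There is a nonnegative Hermitian form $Q$ with $\Av Q\lesssim\delta$ such that
\begin{equation}\label{obs}
\|\phi\|^2\lesssim\|\Pi\phi\|^2+k^{-2}\|\pa_y\phi\|^2+Q(\phi),\qquad\phi\in W(s),\quad s\in[1,2].
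\end{equation}
\end{lemma}

\begin{proof}
Let $f=(H_s-E)\phi$. Then $\|f\|\leq\delta\|\phi\|$ and $\|\nabla\phi\|\lesssim k\|\phi\|$.

\smallskip
{\bf Step 1: Removing the cone points.}
Near each cone point, $dx$ has a primitive that vanishes at the tip. Extend these primitives to a real function $q\in C^\infty(X\setminus\Sigma)$. With $e=|\phi_x|^2+E|\phi|^2$, integration by parts gives the Rellich identity
\[
\int q_x\big(e-s|\phi_y|^2\big)+2s\operatorname{Re}\int q_y\phi_y\overline{\phi_x}=2\operatorname{Re}\int qf\overline{\phi_x}.
\]
To justify it, cut $q$ off near $\Sigma$. Since $|q|\lesssim\dist(\cdot,\Sigma)$, the gradients stay bounded and dominated convergence applies.

The function $1-q_x$ has compact support in $X\setminus\Sigma$. Choose finitely many real smooth $\chi_\nu$ with $\sum\chi_\nu^2\geq1$ on this support, each supported in a square $|x|,|y|\leq r_1(z_\nu)/20$ centred at a point $z_\nu$. Put $c=\min_\nu r_1(z_\nu)/2$. Pairing $f$ with $\chi_\nu^2\phi$ shows that $\int\chi_\nu^2e\lesssim k^2\|\chi_\nu\phi\|^2+k\|\phi\|^2$. Hence
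\[
k^2\|\phi\|^2\leq\int e\lesssim k^2\sum_\nu\|\chi_\nu\phi\|^2+k\|\phi\|\,\|\phi_y\|+k\|\phi\|^2,
\]
and for large $k$,
\begin{equation}\label{loc}
\|\phi\|^2\lesssim\sum_\nu\|\chi_\nu\phi\|^2+k^{-2}\|\pa_y\phi\|^2 .
\end{equation}
Fix $\chi=\chi_\nu$, and let $\Phi(\xi,\tau)$ be the Fourier transform of $\chi\phi$. From
\[
(H_s-E)(\chi\phi)=\chi f-2\pa_x(\chi_x\phi)-2s\pa_y(\chi_y\phi)+(\chi_{xx}+s\chi_{yy})\phi
\]
we get
\begin{equation}\label{sym}
|\xi^2+s\tau^2-E|\,|\Phi|\lesssim|\widehat{\chi f}|+(1+|\xi|+|\tau|)\sum_{|\alpha|\leq2}\big|\widehat{(\pa^\alpha\chi)\phi}\big| .
\end{equation}
We estimate $\iint|\Phi|^2$ over four regions which cover the plane.

\smallskip
{\bf Step 2: Two easy regions.}
The region $|\tau|\geq k/4$ contributes $O(k^{-2}\|\phi\|_*^2)$. In the region $|\tau|\leq k^{1/2}$, $||\xi|-k|\geq N$, where $N\geq4$, we have $|\xi^2+s\tau^2-E|\geq N(|\xi|+k)/2$. By \eqref{sym}, it contributes $O(N^{-2}\|\phi\|^2)$. Fix $N$ so large that this can be absorbed in \eqref{loc}.

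\smallskip
{\bf Step 3: The region $k^{1/2}\leq|\tau|\leq k/4$.}
Let $Q_1(\phi)$ be its contribution. Divide $[1,2]$ into equal intervals of length $\sigma\approx\delta/n^2$. Let $S$ be one of them and $s_0\in S$. For $s\in S$ and $\phi_j(s)\in W(s)$, the numbers $E_j(s)+s$ lie in one interval of length $O(\delta)$. An integration by parts gives $|\widehat{(\pa^\alpha\chi)\phi}(\xi,\tau)|\lesssim|\tau|^{-1}\|\phi\|_*$. So by Lemma \ref{lem:av},
\begin{equation}\label{pt}
\int_S\sum_{\phi_j\in W(s)}\big|\widehat{(\pa^\alpha\chi)\phi_j}(\xi,\tau)\big|^2ds\lesssim\delta\tau^{-2},\qquad|\alpha|\leq2 .
\end{equation}
Put $\xi_0=(E(s_0)-s_0\tau^2)^{1/2}\approx k$ and $D=1+2\sigma\tau^2/\xi_0$. For $s\in S$,
\[
|\xi^2+s\tau^2-E(s)|\geq|\xi^2-\xi_0^2|-\sigma\tau^2 .
\]
If $||\xi|-\xi_0|\geq D$, the right side is at least $\frac12|\xi^2-\xi_0^2|$. Then \eqref{sym}, with $f=(E_j-E)\phi_j$, improves the case $\alpha=0$ of \eqref{pt} by the factor $||\xi|-\xi_0|^{-2}$. For the other $\xi$ we use \eqref{pt} as it stands. Integrating in $\xi$ and $\tau$,
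\[
\int_S\Tr\big(Q_1|_{W(s)}\big)\,ds\lesssim\delta\int_{k^{1/2}}^{k}\tau^{-2}\Big(1+\frac{\sigma\tau^2}k\Big)d\tau\lesssim\delta\,(k^{-1/2}+\sigma).
\]
Summing over the $1/\sigma$ intervals gives $\Av Q_1\lesssim n^2k^{-1/2}+\delta$.

\smallskip
{\bf Step 4: The region $||\xi|-k|\leq N$.}
We treat $\xi=k+t$ with $|t|\leq N$; the other half follows on replacing $\phi$ by $\overline\phi$. By Plancherel's theorem in $y$, the contribution is a constant times
\[
\int_{|t|\leq N}\int|\ell_{\kappa_{t,y},\,y}\,\phi|^2\,dy\,dt,\qquad\kappa_{t,y}(x)=\chi(x,y)e^{-itx}.
\]
By \eqref{amp}, $\ell_{\kappa_{t,y},y}$ is a bounded multiple of $a_{(0,y)}$ plus a functional of seminorm $O(k^{-1/4})$.

Whether a point of the square lies in $\cC$ depends only on $y$. Lemma \ref{lem:transport} gives $[a_{(0,y)}]_k\leq[a_{(x,y)}]_k+O(k^{-1/4}\log k)$ in the square. Averaging in $x$ and using \eqref{NR}, we find
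\[
\int_{(0,y)\notin\cC}[a_{(0,y)}]_k^2\,dy\lesssim k^{-\frac14+\eps}.
\]
When $(0,y)\in C_i$, we use \eqref{av} to replace $a_{(0,y)}$ by the corresponding value of $v_i$. The segment $x=0$ enters $\cC$ a bounded number of times. By \eqref{Av}, this region therefore contributes at most a constant times
\[
\sum_i\|v_i\|^2_{L^2(0,w_i)}+Q_2(\phi),\qquad\text{where }\Av Q_2\lesssim n^2k^{-\frac14+\eps}.
\]

\smallskip
{\bf Step 5: The cylinders.}
The function $-s(v_i''+\eta^2v_i)$ is a Fourier coefficient of $f$, so it has norm $O(\delta\|\phi\|)$. Variation of constants gives
\[
v_i=\alpha_i\sin\eta y+\rho_i,\qquad\sup|\rho_i|\lesssim|v_i(0)|+\delta\|\phi\| .
\]
Pairing with $\sin\eta y$ shows that $|\alpha_1|\lesssim\|\Pi\phi\|+\sup|\rho_1|$. For $i\geq2$, evaluating at $w_i$ and using \eqref{sin} gives $|\alpha_i|\leq k^\eps(|v_i(w_i)|+\sup|\rho_i|)$. Hence
\[
\sum_i\|v_i\|^2\lesssim\|\Pi\phi\|^2+k^{-2\eps}\|\phi\|^2+Q_3(\phi),\qquad
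Q_3=k^{2\eps}\sum_i\big(|v_i(0)|^2+|v_i(w_i)|^2\big).
\]
By \eqref{Av} and \eqref{wall}, $\Av Q_3\lesssim n^2k^{-1/2+4\eps}$.

Let $Q$ be the sum of the forms $Q_1,Q_2,Q_3$ over all $\nu$ and both signs of $\xi$. Since $n^2\lesssim k^{2/9}$ and $\eps<1/200$, we have $\Av Q\lesssim\delta$. Insert Steps 2--5 into \eqref{loc} and absorb the small multiples of $\|\phi\|^2$. This gives \eqref{obs}.
\end{proof}

\begin{lemma}\label{lem:count}
We have $\dim W(s)\leq2$ outside a set of $s$ of measure $O(\delta)$.
\end{lemma}

\begin{proof}
Let $Q_0(\phi)=k^{-2}\|\pa_y\phi\|^2$, $F_j=E_j-E$ and $d=\int_1^2\dim W(s)\,ds$. The $E_j$ are nondecreasing. So only branches with $E_j(1)\leq2k^2$ meet the window, and by Weyl's law there are $O(k^2)$ of them. In particular $d<\infty$. By \eqref{HF}, $\|\pa_y\phi_j\|^2=F_j'+\eta^2$. Also $\int_1^2\mathbf 1_{|F_j|\leq\delta}\,F_j'\,ds\leq2\delta$. Therefore
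\[
\Av Q_0\lesssim\delta+\eta^2k^{-2}d .
\]
Taking traces in \eqref{obs} gives $d\lesssim1+\Av Q_0$. For large $k$ it follows that $d\lesssim1$ and $\Av(Q_0+Q)\lesssim\delta$. By Chebyshev's inequality, outside a set of measure $O(\delta)$ the trace of $Q_0+Q$ on $W(s)$ is so small that these terms can be absorbed in \eqref{obs}. Then $\Pi$ is injective on $W(s)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition \ref{prop:good}]
Put $\vartheta=n^2k^{-1/4+4\eps}$, which tends to zero as $m\to\infty$. Outside a set of $s$ of measure $O(k^{-2\eps})$, we have $\dim W(s)\leq2$, and the integrand in Lemma \ref{lem:diff} is at most $\vartheta^2$. For such $s$ choose a real orthonormal eigenbasis $\{\phi_i\}$ of $W(s)$. Then
\[
\sum_i\|\Pi\phi_i\|^2\geq2-2\vartheta^2,\qquad\sum_i|E_i-E|^2\|\Pi\phi_i\|^2\leq2\vartheta^2 .
\]
So the basis has two elements, and each satisfies $\dist(\phi_i,\cS_{m,n})+|E_i-E|\lesssim\vartheta$. For large $m$, the pair $(m,n)$ is therefore $5\eps$-realized on $X_s$.

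Consider the pairs with $2^l\leq m<2^{l+1}$, and either with a fixed $n$ or with all $n\leq m^{1/9}$. Let $P_l(s)$ be the proportion of them that satisfy \eqref{NR} and \eqref{sin} but are not $5\eps$-realized. We have shown that $\int P_l\,ds\lesssim2^{-2\eps l}$. Thus $\sum_lP_l$ is integrable, and $P_l(s)\to0$ for almost every $s$.

Condition \eqref{NR} holds for a density-one set of $m$. Since $w_i/w$ is irrational, \eqref{sin} holds for each fixed $n$ and all large $m$. Among all $n\leq m^{1/9}$ it fails for a proportion $o(1)$, by the equidistribution of $nw_i/w$ modulo one. Letting $\eps\to0$ along a sequence gives (a) and (b) for almost every $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A real unit vector of $\cS_{m,n}$ has the form $2(Lw)^{-1/2}\cos(kx+\alpha)\sin(\pi ny/w)\mathbf 1_C$. As $m\to\infty$, its microlocal lift tends to the measure in (i). An error $o(1)$ in $L^2$ does not change the limit, so (i) follows from (a).

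By Masur \cite{Ma}, the directions of cylinders are dense in $\mathbb S^1$. Take cylinders with directions $\theta_i\to\theta$, and quantum limits $\mu_i\otimes\nu_{\theta_i}$ from (i). Each visit of a regular geodesic to the $t$-neighbourhood of $\Sigma$ lasts at most $2t$, and for small $t$ the visits are separated by times bounded below. So $\mu_i$ gives this neighbourhood mass $O(t)$, and a subsequence converges to a probability measure $\mu$ on $X\setminus\Sigma$. By a diagonal argument, $\mu\otimes\nu_\theta$ is a quantum limit.

The derivative of $\mu$ in the direction $\theta$ vanishes. If no saddle connection has this direction, the singular orbits have infinite length and so carry no mass. Then $\mu$ is invariant under the flow in the direction $\theta$. For almost every $\theta$, that flow is uniquely ergodic \cite{KMS}.
\end{proof}

\section{Proof of Proposition \ref{prop:NR}}\label{sec:NR}

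Let $\beta$ be a loop at $z$ with $r_1(z)\gtrsim1$, with $r_k\gtrsim1$ on $\beta$, and with $|\beta|_k\lesssim\log k$. Lemma \ref{lem:transport} gives
\begin{equation}\label{interf}
\big|e^{ik\int_\beta dx}-1\big|\,[a_z]_k\lesssim k^{-1/4}\log k .
\end{equation}
So we look for such loops for which the first factor is usually not small.

We first take $(X,C)$ as in Theorem \ref{thm:per}, and let $\cC=C$. The top of $C$ contains a regular point on the boundary of another cylinder. Otherwise it would be glued entirely to the bottom of $C$, and $\overline C$ would be all of $X$. The same holds for the bottom. Let $Z$ consist of two such points, and take $c$ so small that $Z\subset K_c$.

Each point $z$ of $Z$, and almost every point $z$ of $K_c$, lies in the closure of a cylinder $C'$ whose circumference $L'$ is incommensurable with $L$. For large $k$, a vertical segment of $g_k$-length at most $c/2$ joins $z$ to a closed geodesic of $C'$ at $g_k$-distance at least $c/2$ from $\pa C'$. Follow the segment, go once round the geodesic, and return. This loop has $r_k\gtrsim1$, $|\beta|_k\lesssim1$ and $\int_\beta dx=L'$. By equidistribution, $|e^{2\pi imL'/L}-1|\geq k^{-\eps/2}$ for a density-one set of $m$. Now \eqref{interf} gives \eqref{NR}.

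On a generic surface the horizontal flow outside the cylinders has no closed orbits, and a fixed loop may have $|\beta|_k$ as large as a power of $k$. The next lemma provides short loops at every scale, with no Diophantine assumption.

\begin{lemma}\label{lem:loop}
Let $K\subset X\setminus\Sigma$ be compact and path-connected. Suppose that $K$ meets no horizontal cylinder and contains a closed path along which $\int dy\neq0$. Then for all $k\geq2$ and $z\in K$ there is a loop $\beta$ at $z$ in $X\setminus\Sigma$ with
\[
r_k\gtrsim1\ \text{on }\beta,\qquad|\beta|_k\lesssim\log k,\qquad\int_\beta dy\neq0 .
\]
The constants depend only on $X$ and $K$.
\end{lemma}

\begin{proof}
We adapt the usual construction of short generators of a fundamental group \cite{Gr}. Distances, discs and areas refer to $g_k$. Write $r=r_k$ and $\rho=\dist(\cdot,\Sigma)$. On $K$ we have $1\lesssim r\lesssim k^{1/4}$.

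Choose a maximal set of points $z_0=z,z_1,\dots$ of $K$ such that the discs $D(z_i,R_i/100)$ are disjoint, where $R_i=r(z_i)$. This set is finite. Since $r$ is $1$-Lipschitz, the discs $D_i=D(z_i,R_i/40)$ cover $K$. If $D_i$ meets $D_j$, then both lie in $D(z_i,R_i/10)$, and we join $z_i$ to $z_j$ by the segment in that disc. This gives a connected graph. Each edge has $|\cdot|_k\leq1$, and $r\gtrsim1$ on it. Every closed path in $K$ is homotopic in $X\setminus\Sigma$ to a closed edge path.

Call a vertex \emph{conical} if $\rho(z_i)\leq10R_i$. The set $\{\rho\leq R\}$ is swept out by segments of length at most $R$ issuing from $\Sigma$. The total cone angle does not depend on $k$, so this set has area $O(R^2)$. The conical vertices with $R\leq R_i\leq2R$ are centres of disjoint discs of area $\gtrsim R^2$ in $\{\rho\leq21R\}$. There are thus $O(1)$ of them, and $O(\log k)$ conical vertices in all.

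\smallskip
{\bf Case 1: All vertices are conical.}
A spanning tree gives generators of the fundamental group of the graph at $z$, each with $O(\log k)$ edges. The closed form $dy$ has nonzero integral over some closed edge path, and hence over one of these generators.

\smallskip
{\bf Case 2: Some vertex is not conical.}
A shortest edge path from $z$ to such a vertex $z_i$ has $O(\log k)$ edges. It suffices to find a suitable loop at $z_i$.

The exponential map $\pi:D(0,10R_i)\to X\setminus\Sigma$ at $z_i$ is a translation in local charts. If $\pi(p)=\pi(p+e)$ for one $p$, then by connectedness this holds whenever both sides are defined. Call such an $e$ a period. The map $\pi$ is injective on $D(0,R_i)$ and on no larger concentric disc, so a shortest nonzero period $e$ has length $2R_i$. The segment $[-e/2,e/2]$ maps to a closed geodesic through $z_i$. It is not horizontal, because $z_i\in K$. As there is no shorter period, $\pi$ is injective on the disc of radius $R_i$ about any point of the segment. So $r\geq R_i$ along the geodesic, and it has $|\cdot|_k\leq2$.
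\end{proof}

Now work in a chart of $\cV$, with core curve $\gamma$. For almost every $\by$ in the hyperplane $\by(\gamma)=0$,
\begin{equation}\label{gen}
\{\alpha\in H_1(X,\Sigma;\Q):\by(\alpha)=0\}=\Q[\gamma].
\end{equation}
Fix a surface $X$ with this property, and let $\cC$ be the union of all its horizontal cylinders. By Lemma \ref{lem:cyl}, they have circumference $L$, and $w_i/w\notin\Q$ for $i\geq2$. Let $Z$ be the set of midpoints of the horizontal saddle connections.

Complete the primitive class $[\gamma]$ to a basis of $H_1(X,\Sigma;\Z)$, and use it to give coordinates to $\bx$. Keep $\by$ and $\bx(\gamma)=L$ fixed, and let the other coordinates of $\bx$ range over a small cube $U$ about those of $X$. By Fubini's theorem, it suffices to show that the resulting surface $X(\bx)$ is non-resonant for almost every $\bx\in U$.

On each triangle, the identification $T_\bx:X\to X(\bx)$ of Section \ref{sec:red} has linear part $(x,y)\mapsto(ax+by,y)$, with $a$ near $1$ and $b$ near $0$. So it maps horizontal cylinders and their boundaries to those of $X(\bx)$, and it preserves their widths. If $U$ is small, it is $2$-bi-Lipschitz for all the metrics $g_k$, $k\geq1$, at once. By Lemma \ref{lem:r}, it changes $r_k$ by a factor at most $2$, and hence $|\cdot|_k$ by a factor at most $4$.

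Fix $c>0$. The set $K_c$ of $X(\bx)$ lies in $T_\bx(K_{c/2})$. By Lemma \ref{lem:cyl}, the compact set $K_{c/2}\cup Z$ is covered by finitely many sets $K$ as in Lemma \ref{lem:loop}. For $z\in K_{c/2}\cup Z$ and $k=2\pi m/L$, take the loop $\beta$ that this lemma gives on $X$. It does not depend on $\bx$. Applying \eqref{interf} on $X(\bx)$ to $T_\bx\beta$, we get, uniformly in $\bx$ and $z$,
\[
\big|e^{ik\bx(\beta)}-1\big|\,[a_{T_\bx z}]_k\lesssim k^{-1/4}\log k .
\]
Since $\by(\beta)\neq0$, the integral class $[\beta]$ is not a multiple of $[\gamma]$. So $\bx(\beta)$ depends on one of the coordinates of $U$ with a nonzero integer slope. It follows that $|e^{ik\bx(\beta)}-1|\leq t$ only on a set of measure $O(t)$. Hence
\[
\big|\{\bx\in U:[a_{T_\bx z}]_k>t\}\big|\lesssim t^{-1}k^{-1/4}\log k,\qquad t>0 .
\]
By \eqref{amp} we also have $[a_{T_\bx z}]_k\lesssim1$, and so
\[
\int_U\int_{K_{c/2}}[a_{T_\bx z}]_k^2\,dz\,d\bx\lesssim k^{-1/4}\log k .
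\]
By these two bounds, for each $m$ the condition \eqref{NR} on $X(\bx)$, with the set $T_\bx Z$, fails only for $\bx$ in a set of measure $O(k^{-\eps}\log k)$. Sum over dyadic blocks of $m$, as in the proof of Proposition \ref{prop:good}. We find that for almost every $\bx$ it fails only for a set of $m$ of density zero. Letting $c,\eps\to0$ along a sequence completes the proof of Proposition \ref{prop:NR}.\qed

\appendix
\section{Two geometric lemmas}\label{sec:app}

\begin{lemma}\label{lem:cyl}
Let $C$ be a horizontal cylinder whose core $\gamma$ satisfies \eqref{gen}. Let $\cC$ be the union of all horizontal cylinders $C_1=C,\dots,C_p$. Then they all have circumference $L$, and $w_i/w_1\notin\Q$ for $i\geq2$. The set $X\setminus(\Sigma\cup\cC)$ is a surface with boundary, and each of its components contains a closed path along which $\int dy\neq0$.
\end{lemma}

\begin{proof}
Let $\alpha$ be a horizontal saddle connection or a horizontal core curve, oriented like $\gamma$. By \eqref{gen}, $[\alpha]=q[\gamma]$, and $q>0$ because $\int_\alpha dx>0$. In particular $\pa\alpha=0$, so $\alpha$ is a simple closed curve. Now $H_1(X)$ injects into $H_1(X,\Sigma)$, and a nonzero class of a simple closed curve is primitive. Hence $q=1$, and $\alpha$ has length $L$.

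Let $\tau_i$ be a saddle connection crossing $C_i$ upwards. Suppose $aw_1=bw_i$ with integers $a,b$ and $i\geq2$. Then $a[\tau_1]-b[\tau_i]\in\Q[\gamma]$. Its intersection number with $\gamma$ therefore vanishes, and so $a=0$.

By the first paragraph, the top and the bottom of each $C_i$ are single saddle connections. No saddle connection has cylinders on both sides, since the angle at its endpoint would then be $\pi+\pi$. So $X\setminus(\Sigma\cup\cC)$ is a surface whose boundary consists of the open saddle connections bounding the $C_i$. Each component has positive area and is invariant under the horizontal flow, and singular orbits have area zero. By Poincar\'e recurrence, the component contains a recurrent orbit in its interior. This orbit is not closed, as it lies in no cylinder. Closing a piece of it by a short vertical segment gives the required path.
\end{proof}

\begin{lemma}\label{lem:r}
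Let $\rho_k(z)$ be the $g_k$-distance from $z$ to $\Sigma$. Let $l_k(z)$ be the infimum of the $g_k$-lengths of the loops at $z$ that are not contractible in $X$. Then $r_k=\min(\rho_k,l_k/2)$.
\end{lemma}

\begin{proof}
Clearly $r_k\leq\rho_k$. A loop at $z$ shorter than $2r_k(z)$ stays in an embedded disc, so $r_k\leq l_k/2$. If $r_k(z)<R<\rho_k(z)$, the exponential map at $z$ is not injective on the disc of radius $R$. Two radii with the same endpoint in $X$ then form a loop of length at most $2R$. The integral of $dx+i\,dy$ over this loop is nonzero, so it is not contractible.
\end{proof}

\end{document}
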